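# Nearly Optimal Agnostic Tomography of Mixed States Beyond Product States

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study *computationally efficient agnostic tomography* of mixed states. Given copies of an arbitrary $n$-qubit state $\rho$, the goal is to find a state in a prescribed class whose trace distance to $\rho$ is comparable to the best possible distance $\mathrm{opt}$. Dimension-independent guarantees were known for product states, and the case of thermal states was left open.

We solve the problem for *fermionic Gaussian states*, that is, for thermal states of arbitrary quadratic Hamiltonians at every temperature. In time $\mathrm{poly}(n,1/\eta)$, and with single-copy measurements, our algorithm finds a Gaussian state $\hat\sigma$ such that
$$d_{\rm tr}(\rho,\hat\sigma)\le O(\mathrm{opt}\log(1/\mathrm{opt}))+\eta .$$
A known statistical query lower bound matches this error up to a $\log\log(1/\mathrm{opt})$ factor.

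As a second application, we consider high-temperature Gibbs states of interacting bounded-degree Hamiltonians. For them we obtain error
$$O\big(\mathrm{opt}\sqrt{\log(1/\mathrm{opt})}\big)+\eta .$$

Both results rest on a non-commutative version of Novikov's *spectral covariance filtering*. A semidefinite program finds observables whose variance is too large, and a weak measurement removes the part of the state that is responsible.

## 1 Introduction

Efficient tomography usually assumes that the unknown state lies exactly in a structured class. This assumption is fragile. Learners for Gaussian states and Gibbs states estimate few-body expectation values and fit parameters to them. A perturbation of size $\varepsilon$ in trace distance can move all of these values at once, and the resulting error grows polynomially with the number of qubits.

Agnostic tomography [GIKL24] asks for algorithms that survive such perturbations. The first results concerned classes of pure states [GIKL24, CGYZ25, BBK+25]. Arulandu, Diakonikolas, Kane and Li [ADKL25] describe the mixed case as a central open problem, and they single out thermal states and finite-temperature mean-field theory. They solve it for product states of qubits, by a reduction to classical robust statistics.

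We give algorithms for the two most studied tractable families of thermal states. The first is the family of fermionic Gaussian states. It is the variational class of Hartree–Fock–Bogoliubov theory at zero and positive temperature [BLS94]. Its members can be highly entangled, and they need not have any locality or spectral gap. The second is the family of high-temperature Gibbs states of local Hamiltonians.

Neither family has a known reduction to a classical problem, because the relevant observables do not commute. We therefore apply the robust estimation method of [Nov25] to the state itself.

### 1.1 Problem Set-Up

**Definition 1.1.** In *agnostic tomography* for a class $\mathcal S$ of $n$-qubit states, an algorithm receives independent copies of an arbitrary state $\rho$ and outputs a classical description of some $\hat\sigma\in\mathcal S$. Its error is compared with $\mathrm{opt}=\min_{\sigma\in\mathcal S}d_{\rm tr}(\rho,\sigma)$, which it does not know.

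Let $\gamma_1,\dots,\gamma_{2n}$ be the Jordan–Wigner Majorana operators. They are Pauli operators with $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}$. Let $\mathcal A$ be the real space of Hermitian $2n\times 2n$ matrices with purely imaginary entries. For $H,G\in\mathcal A$ put
$$\langle H,G\rangle=\tfrac12\operatorname{Tr}(HG),\qquad q(H)=\tfrac12\sum_{a,b}H_{ab}\gamma_a\gamma_b .$$
The *covariance* of $\rho$ is the matrix $G\in\mathcal A$ with $\operatorname{Tr}(\rho\gamma_a\gamma_b)=(\mathrm{Id}-G)_{ab}$. It satisfies $\operatorname{Tr}(\rho\, q(H))=\langle H,G\rangle$ and $\|G\|\le1$. We call every $G\in\mathcal A$ with $\|G\|\le 1$ a covariance.

**Definition 1.2.** The *Gaussian state* $\sigma_G$ is the unique state with covariance $G$ that obeys Wick's formula (see [Bra05]). That is, odd products of Majorana operators have mean zero, and
$$\operatorname{Tr}(\sigma_G\gamma_{a_1}\cdots\gamma_{a_{2k}})=\sum_{\pi}\operatorname{sgn}(\pi)\prod_{\{i<j\}\in\pi}(\mathrm{Id}-G)_{a_ia_j},$$
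where $\pi$ ranges over the pairings of $[2k]$.

Equivalently, Gaussian states are the states proportional to $e^{q(H)}$, together with their limits.

**Definition 1.3.** Distinct non-identity Pauli strings $X_1,\dots,X_m$ are *$g$-local* if each acts on at most $g$ qubits and shares a qubit with at most $g$ of the others. For $\theta\in\mathbb R^m$, the *Gibbs state* $\sigma_\theta$ is the state proportional to $\exp(\sum_a\theta_aX_a)$. The inverse temperature is absorbed into $\theta$.

**Error Metric.** We use the trace distance $d_{\rm tr}(\rho,\sigma)=\frac12\|\rho-\sigma\|_1$. Measuring an observable in $\rho$ and in $\sigma$ gives distributions at total variation distance at most $d_{\rm tr}(\rho,\sigma)$.

**Notation.** The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$. We write $x_+=\max\{x,0\}$ and $L=\log(1/\varepsilon)$. For Pauli operators $X_1,\dots,X_m$, the *mean* of $\rho$ is $\mu(\rho)=(\operatorname{Tr}\rho X_a)_{a\in[m]}$.

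### 1.2 Results

We begin with Gaussian states.

**Theorem 1.4.** *There are an absolute constant $C$ and a quantum algorithm with the following property. Given $\eta,\delta\in(0,1)$ and copies of an arbitrary $n$-qubit state $\rho$, the algorithm runs in time $\mathrm{poly}(n,1/\eta,\log(1/\delta))$ and measures one copy at a time. With probability at least $1-\delta$, it outputs a covariance $\hat G$ such that*
$$d_{\rm tr}(\rho,\sigma_{\hat G})\le C\cdot\mathrm{opt}\cdot\log(2/\mathrm{opt})+\eta,\qquad \mathrm{opt}=\min_G d_{\rm tr}(\rho,\sigma_G).$$

Nothing is assumed about $\rho$ or about the closest Gaussian state. In particular, that state may have pure, nearly pure and maximally mixed modes at the same time.

We know of no earlier polynomial-time algorithm for this problem whose error is independent of $n$. Estimating the covariance of $\rho$ directly gives error $O(n\cdot\mathrm{opt})$, by the bounds of [BMEL25]. The factor $n$ is real. The state $(1-\varepsilon)|0^n\rangle\langle0^n|+\varepsilon|1^n\rangle\langle1^n|$ is $\varepsilon$-close to the vacuum, but the Gaussian state with the same covariance is at distance $1-(1-\varepsilon)^n$ from the vacuum. Hypothesis selection [BO21] gives error $O(\mathrm{opt})+\eta$ with polynomially many copies, but in exponential time.

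The logarithm is probably necessary for efficient algorithms. A quantum statistical query returns the mean of an observable of norm at most one, up to a tolerance. For product states, [ADKL25] prove that error
$$o\big(\mathrm{opt}\log(1/\mathrm{opt})/\log\log(1/\mathrm{opt})\big)$$
requires $n^{\omega(1)}$ queries or tolerance $n^{-\omega(1)}$. Their hard instances are diagonal, and diagonal product states are Gaussian. Any output can be rounded to the nearest diagonal product state without further queries, so their bound applies here. Our algorithm makes polynomially many such queries with inverse polynomial tolerance. It is therefore optimal in this model up to the $\log\log$ factor.

#### 1.2.1 Applications for Interacting Hamiltonians

The filter behind Theorem 1.4 does not depend on Wick's formula. It also yields the following result.

**Theorem 1.5.** *For every $g\ge 1$ there are $\beta,C>0$ and a quantum algorithm with the following property. The algorithm is given $g$-local operators $X_1,\dots,X_m$, numbers $\eta,\delta\in(0,1)$, and copies of an arbitrary $n$-qubit state $\rho$. It runs in time $\mathrm{poly}(n,1/\eta,\log(1/\delta))$ and measures one copy at a time. With probability at least $1-\delta$, it outputs $\hat\theta\in[-\beta,\beta]^m$ such that*
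$$d_{\rm tr}(\rho,\sigma_{\hat\theta})\le C\cdot\mathrm{opt}\sqrt{\log(2/\mathrm{opt})}+\eta,\qquad \mathrm{opt}=\min_{\|\theta\|_\infty\le\beta}d_{\rm tr}(\rho,\sigma_\theta).$$
*If $\mathrm{opt}\le1/C$, the same bound holds for $\|\hat\theta-\theta\|_2$, where $\theta$ is any fixed minimizer.*

Fitting local expectation values, as in [HKT22], can give error of order $\sqrt m\cdot\mathrm{opt}$ in $\ell_2$. Our rate matches the statistical query lower bound of [DKS22] for nearly unbiased binary product distributions. These are Gibbs states with $X_a=Z_a$.

## 2 Techniques

Classical filtering [DKK+16] detects outliers by comparing the observed variance of a test function with the variance that clean data would have. For covariance estimation, this requires knowing the fourth moment.

Novikov [Nov25] estimates the covariance of the spatial sign of an elliptical vector, whose fourth moment is unknown. Two ideas make this possible:

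- The filter tests only a chosen set $\mathcal V$ of directions, which determines the norm of the final error. It searches over a semidefinite relaxation $\mathcal P$ of $\mathcal V\otimes\mathcal V$.
- The fourth moment is needed only on $\mathcal P$, and only approximately. Its error is controlled by the error of the previous estimate, so the estimation can proceed in stages.

We use both ideas, though not the spatial sign itself. The following definition is our analogue of the generalized stability of [Nov25].

**Definition 2.1 (Stability of a State).** Let $X_1,\dots,X_m$ be Pauli operators, possibly with signs. Let $c\in[-1,1]^m$, let $Q$ be a real symmetric $m\times m$ matrix, and let $\mathcal P$ be a set of real positive semidefinite $m\times m$ matrices. The *score* of $M\in\mathcal P$ is
$$S_M=\sum_{a,b}M_{ab}(X_a-c_a)(X_b-c_b)\succeq0 .$$
A state $\sigma$ is *$(\varepsilon,\lambda,\mathcal P)$-stable with respect to $c$ and $Q$* if every $M\in\mathcal P$ satisfies

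1. $|\operatorname{Tr}(\sigma S_M)-\operatorname{Tr}(MQ)|\le\lambda$, and
2. $\operatorname{Tr}(\sigma S_M^p)\le(\lambda/(e\varepsilon))^p$ for $p=\lceil3L\rceil$.

**Filtering a State.** Suppose that $d_{\rm tr}(\rho,\sigma)\le\varepsilon$. In general $\rho$ cannot be split into inliers and outliers, since both states may be pure. Moreover, a measurement that rejects with probability $\varepsilon$ can disturb a state by $\sqrt\varepsilon$, which we cannot afford.

We therefore use a filter that acts only where the score exceeds $\lambda/\varepsilon$. Stability implies that all our filters together disturb $\sigma$ by only $O(\varepsilon)$, even though they do not commute. Filters contract the trace norm, so the filtered $\rho$ stays $O(\varepsilon)$-close to $\sigma$. On the other hand, each filter removes a definite amount of mass from $\rho$, so the process stops. We then know the mean of $\sigma$ up to $O(\sqrt{\varepsilon\lambda})$ in all tested directions.

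**Test Observables.** Frobenius error in the covariance does not control trace distance, as nearly pure modes must be learned to relative accuracy. Let $v_G(H)$ be the variance of $q(H)$ in $\sigma_G$. We show that trace distance near $\sigma_G$ is controlled by the norm
$$\|\Delta\|_G=\max_{H\in\mathcal V_G}\langle H,\Delta\rangle,\qquad \mathcal V_G=\{H\in\mathcal A:\ \|H\|\le1,\ v_G(H)\le1\}.$$
This extends a characterization that [ADKL25] gave for binary product distributions.

Maximizing a variance over $\mathcal V_G$ is not a convex problem. We relax it to
$$\mathcal P_G=\Big\{\sum_kH_k\otimes H_k:\ \sum_kH_k^2\preceq\mathrm{Id},\ \sum_kv_G(H_k)\le1\Big\},$$
which is the feasible set of a semidefinite program. The corresponding score is a sum of squares of non-commuting quadratic observables. We bound its moments by purifying $\sigma_G$ and counting particles.

**Fourth Moment.** The reference $Q$ should be the quadratic form $v_G$, which depends on the unknown $G$. We use $v_{\hat G}$ instead, where $\hat G$ is the current estimate. On $\mathcal P_{\hat G}$, this costs only $O(D)$, where $D=\|\hat G-G\|_G$. One run of the filter therefore improves the error from $D$ to $O(\sqrt{\varepsilon D}+\varepsilon L)$, as long as $D$ is below a small constant.

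**Estimation in Stages.** It remains to find a first estimate. We apply a noise channel that maps $\sigma_G$ to $\sigma_{sG}$. At $s=0$ the answer is known. We then raise $s$ to $1$ in small steps and run the filter once after each step.

## 3 Related Work and Future Directions

### 3.1 Related Work

Filtering was introduced in [DKK+16]. For classical Ising models, [DKSS21] iterate a filter whose reference is computed from the current parameter. Our outer loop for Gibbs states follows that scheme.

Tomography of exactly Gaussian mixed states is studied in [BMEL25], and Hamiltonian learning from exact Gibbs states in [AAKS21, HKT22, BLMT24]. A different model, in which an adversary changes measurement outcomes, is studied in [ABCL25].

Lemma A.3 is a variant of the quantum union bound [Gao15, OV22]. The operator norm bound in Lemma B.3 is the infinitesimal form of an inequality from [BMEL25]. The particle number estimates in Appendix C are standard in many-body theory. Cluster expansions of the kind used in Appendix E appear in [NR04, MH21, HKT22].

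### 3.2 Future Directions

We have not optimized the number of copies. Our measurements are adaptive and act on all qubits of a copy, and it would be useful to know whether simpler ones suffice. Bosonic Gaussian states and low-temperature interacting systems are natural next targets, and our results do not cover them.

## A Filtering Algorithm

We work in the setting of Definition 2.1. We assume that $0<\varepsilon\le1/20$, that $\lambda\ge\varepsilon$, and that $\operatorname{Tr}M\le R$ on $\mathcal P$ for some $R\ge1$. We also assume that linear functions can be approximately maximized over $\mathcal P$ in polynomial time. Put
$$t=\lambda/\varepsilon,\qquad B=\max\{4mR,\lambda\},\qquad T=\lfloor B/\lambda\rfloor,\qquad \xi=\varepsilon/(20mR).$$
Since $\sum_{a,b}|M_{ab}|\le mR$, we have $0\preceq S_M\preceq B$.

> **Algorithm A.1 (Filtering).** Let $W_0=\mathrm{Id}$. For $j=0,\dots,T-1$:
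>
> 1. Let $\rho_j=W_j\rho W_j^*$ and $\tau_j=\rho_j/\operatorname{Tr}\rho_j$. Using fresh copies, estimate the means of all $X_a$ and all $\frac12(X_aX_b+X_bX_a)$ in $\tau_j$ up to $\xi$.
> 2. Using these estimates, find $M\in\mathcal P$ that maximizes $\operatorname{Tr}(\tau_jS_M)-\operatorname{Tr}(MQ)$ up to $\lambda/3$.
> 3. If the value found is at most $7\lambda$, return the estimate $\hat\mu$ of $\mu(\tau_j)$.
> 4. Otherwise let $K_{j+1}=\mathrm{Id}-(S_M-t)_+/B$ and $W_{j+1}=K_{j+1}W_j$.

To perform step 1, we pass a copy of $\rho$ through measurements whose accepting Kraus operators are $K_1,\dots,K_j$, and then measure a Pauli operator. If some measurement rejects, we record zero. Averaging estimates both $\operatorname{Tr}\rho_j$ and the Pauli expectations in $\rho_j$.

We implement each $K_i$ up to error $\xi/(100T)$ by Fact F.1. As long as $\operatorname{Tr}\rho_j\ge 0.8$, this biases the estimates by less than $\xi/2$. If the estimate of $\operatorname{Tr}\rho_j$ falls below $1/2$, or if the loop ends, the algorithm returns zero. Hence it always runs in time $\mathrm{poly}(n,m,R,1/\varepsilon,\log(1/\delta))$, where $\delta$ is the allowed probability that some estimate is inaccurate.

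**Theorem A.2.** *Let $\sigma$ be $(\varepsilon,\lambda,\mathcal P)$-stable with respect to $c$ and $Q$, and let $d_{\rm tr}(\rho,\sigma)\le\varepsilon$. With probability at least $1-\delta$, Algorithm A.1 returns $\hat\mu$ such that $\|\hat\mu-\mu(\sigma)\|_\infty\le9\varepsilon$ and*
$$|\langle h,\hat\mu-\mu(\sigma)\rangle|\le13\sqrt{\varepsilon\lambda}\qquad\text{whenever }hh^\top\in\mathcal P .$$

The proof uses the following bound on the total disturbance.

**Lemma A.3.** *If $0\preceq K_i\preceq\mathrm{Id}$ and $W=K_j\cdots K_1$, then*
$$\|W\sigma W^*-\sigma\|_1\le2\Big(\sum_i\operatorname{Tr}\sigma(\mathrm{Id}-K_i)\Big)^{1/2}.$$

*Proof.* Let $\psi$ purify $\sigma$. Let $K$ be one of the $K_i$, and put $E=\mathrm{Id}-K$. Since $\mathrm{Id}-K^2\succeq E\succeq0$, every vector $\phi$ satisfies
$$\|K\phi-\psi\|^2-\|\phi-\psi\|^2=-\langle\phi,(\mathrm{Id}-K^2)\phi\rangle+2\operatorname{Re}\langle\psi,E\phi\rangle\le\langle\psi,E\psi\rangle-\langle\phi-\psi,E(\phi-\psi)\rangle\le\operatorname{Tr}(\sigma E).$$
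Summing over $i$ gives $\|W\psi-\psi\|^2\le\sum_i\operatorname{Tr}\sigma(\mathrm{Id}-K_i)$. Finally, $\|\phi\phi^*-\psi\psi^*\|_1\le2\|\phi-\psi\|$ when $\|\phi\|\le1$, and the partial trace does not increase the trace norm. ∎

*Proof of Theorem A.2.* Assume that all estimates are accurate. Then $\operatorname{Tr}(\tau_jS_M)$ is known up to $3mR\xi\le\lambda/3$ for all $M\in\mathcal P$. Since $(x-t)_+\le x^p/t^{p-1}$ for $x\ge0$, condition 2 of stability gives
$$\operatorname{Tr}\sigma(S_M-t)_+\le te^{-p}\le\varepsilon^2\lambda .\tag{A.1}$$

*The state stays close to $\sigma$.* By (A.1) and Lemma A.3, for $j\le T$,
$$\|W_j\sigma W_j^*-\sigma\|_1\le2\sqrt{T\varepsilon^2\lambda/B}\le2\varepsilon .$$
Since $\|W_j\|\le1$, we also have $\|W_j(\rho-\sigma)W_j^*\|_1\le2\varepsilon$. Thus $\|\rho_j-\sigma\|_1\le4\varepsilon$, and so
$$\operatorname{Tr}\rho_j\ge1-4\varepsilon\ge 0.8,\qquad d_{\rm tr}(\tau_j,\sigma)\le4\varepsilon .\tag{A.2}$$

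*The algorithm returns in step 3.* If it reaches step 4, then $\operatorname{Tr}(\tau_jS_M)\ge\operatorname{Tr}(MQ)+6\lambda$. By (A.2) and condition 1,
$$\operatorname{Tr}\big(\tau_j\min\{S_M,t\}\big)\le\operatorname{Tr}(\sigma S_M)+4\varepsilon t\le\operatorname{Tr}(MQ)+5\lambda .$$
Hence $\operatorname{Tr}\tau_j(S_M-t)_+\ge\lambda$. As $K_{j+1}^2\preceq K_{j+1}$, it follows that $\operatorname{Tr}\rho_{j+1}\le(1-\lambda/B)\operatorname{Tr}\rho_j$. If this happened $T\ge B/(2\lambda)$ times, we would get $\operatorname{Tr}\rho_T\le e^{-1/2}$, contradicting (A.2).

*The output is accurate.* Let $\tau$ be the final state. The $\ell_\infty$ bound follows from (A.2).

Now let $hh^\top\in\mathcal P$. Let $\nu_\tau$ and $\nu_\sigma$ be the distributions of the observable $O=\sum_ah_a(X_a-c_a)$ in the two states. Since $O^2=S_{hh^\top}$, the stopping rule and condition 1 give
$$\int x^2\,d\nu_\tau\le h^\top Qh+8\lambda\le\int x^2\,d\nu_\sigma+9\lambda .$$
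Write $\nu_\tau-\nu_\sigma=\nu_+-\nu_-$ for the Jordan decomposition. Both parts have mass at most $4\varepsilon$, and $\nu_-\le\nu_\sigma$. By (A.1), $\int x^2d\nu_-\le4\varepsilon t+\varepsilon^2\lambda\le5\lambda$. Therefore $\int x^2d\nu_+\le14\lambda$. By Cauchy–Schwarz,
$$|\langle h,\mu(\tau)-\mu(\sigma)\rangle|\le\sqrt{4\varepsilon}\,\big(\sqrt{5\lambda}+\sqrt{14\lambda}\big)\le12\sqrt{\varepsilon\lambda}.$$
Replacing $\mu(\tau)$ by $\hat\mu$ adds at most $\sqrt{mR}\,\xi\le\sqrt{\varepsilon\lambda}$. ∎

## B Fourth Moment of Gaussian States

For a covariance $G$, put $P_\pm=(\mathrm{Id}\pm G)/2$, so that $0\preceq P_\pm\preceq\mathrm{Id}$. In Wick's formula for $\operatorname{Tr}(\sigma_Gq(H)^2)$, one pairing gives the squared mean. The other two are equal, because $H^\top=-H$. Therefore
$$v_G(H)=\tfrac12\operatorname{Tr}\big(H(\mathrm{Id}-G)H(\mathrm{Id}+G)\big)=\tfrac12\operatorname{Tr}(H^2-HGHG)=2\|P_-^{1/2}HP_+^{1/2}\|_F^2 .\tag{B.1}$$
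In particular $v_G(H)\le\|H\|_F^2$, so $\mathcal V_G$ contains the Frobenius unit ball. It is also contained in the operator norm unit ball. Hence
$$\tfrac12\|\Delta\|_F\le\|\Delta\|_G\le\tfrac12\|\Delta\|_1 .\tag{B.2}$$

Call a finite family $(H_k)$ in $\mathcal A$ *bounded* if $\sum_kH_k^2\preceq\mathrm{Id}$. For such a family, write $V_G=\sum_kv_G(H_k)$. The next lemma plays the role of the adequacy condition of [Nov25].

**Lemma B.1.** *If $(H_k)$ is bounded and $V_G\le1$, then $\sum_k\langle H_k,\Delta\rangle^2\le\|\Delta\|_G^2$ for all $\Delta\in\mathcal A$.*

*Proof.* Let $u$ be a real unit vector and $H=\sum_ku_kH_k$. Cauchy–Schwarz gives $\|H\|^2\le\|\sum_kH_k^2\|\le1$ and $v_G(H)\le V_G\le1$. So $H\in\mathcal V_G$. Now maximize $\langle H,\Delta\rangle$ over $u$. ∎

**Lemma B.2.** *Let $G$ and $G'=G+\Delta$ be covariances. Every bounded family satisfies*
$$|V_{G'}-V_G|\le4\max\{1,\sqrt{V_G}\}\,\|\Delta\|_G+2\|\Delta\|_G^2 .$$
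*If $\|\Delta\|_G\le1/20$, then the norms $\|\cdot\|_G$ and $\|\cdot\|_{G'}$ are within a factor $\sqrt2$ of each other.*

*Proof.* Let $U=\sum_kH_kGH_k\in\mathcal A$. By (B.1),
$$V_{G'}-V_G=-2\langle U,\Delta\rangle-\tfrac12\sum_k\operatorname{Tr}(H_k\Delta H_k\Delta).$$
By (B.2), the last sum has absolute value at most $\sum_k\|H_k\Delta\|_F^2\le\|\Delta\|_F^2\le4\|\Delta\|_G^2$.

For the first term, $-\mathrm{Id}\preceq G\preceq\mathrm{Id}$ implies $\|U\|\le1$. Let $A_k=P_-^{1/2}H_kP_+^{1/2}$, so that $\sum_k\|A_k\|_F^2=V_G/2$. Using $G=P_+-P_-$,
$$P_-^{1/2}UP_+^{1/2}=\sum_kA_k\big(P_+^{1/2}H_kP_+^{1/2}\big)-\sum_k\big(P_-^{1/2}H_kP_-^{1/2}\big)A_k .$$
Each sum is the product of a block row and a block column. One factor has Frobenius norm $\sqrt{V_G/2}$. The other has operator norm at most one, since the family is bounded. So $v_G(U)\le4V_G$, and $U/(2\max\{1,\sqrt{V_G}\})\in\mathcal V_G$. This proves the inequality.

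Now let $\|\Delta\|_G\le1/20$, and apply the inequality to a single matrix $H$ with $\|H\|\le1$. It shows that if one of $v_G(H)$ and $v_{G'}(H)$ is at most $1$, then the other is at most $2$. ∎

**Lemma B.3.** *If $G,G'$ are covariances and $\|G'-G\|_G\le1/20$, then $d_{\rm tr}(\sigma_G,\sigma_{G'})\le\|G'-G\|_G$.*

*Proof.* Fix a Hermitian operator $A$ with $\|A\|\le1$. By Wick's formula, $f(G)=\operatorname{Tr}(\sigma_GA)$ is a polynomial in $G$. We may assume that $A$ contains only even monomials in the $\gamma_a$, since averaging it with its conjugate by the parity operator does not change $f$.

Let $H\in\mathcal A$ be the gradient of $f$ at a covariance $G$. We claim that $H\in\mathcal V_G$. Given the claim, we integrate along the segment $G_s=G+s(G'-G)$ and use Lemma B.2:
$$|f(G')-f(G)|\le\int_0^1\|G'-G\|_{G_s}\,ds\le\sqrt2\,\|G'-G\|_G .$$
Taking the supremum over $A$ proves the lemma.

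To prove the claim, let $\gamma_I$ be the ordered product over an even set $I\subseteq[2n]$. For $c<d$ in $I$, define the sign $s_{cd}$ by $\gamma_I=s_{cd}\,\gamma_{I\setminus\{c,d\}}\gamma_c\gamma_d$. For $\Delta\in\mathcal A$, let $\ell_\Delta(Y)$ be the derivative of $\operatorname{Tr}(\sigma_GY)$ in direction $\Delta$. Differentiating Wick's formula shows that $\ell=\ell_\Delta$ satisfies
$$\ell(\gamma_I)=\sum_{c<d\text{ in }I}s_{cd}\operatorname{Tr}(\sigma_G\gamma_{I\setminus\{c,d\}})\,\ell(\gamma_c\gamma_d).\tag{B.3}$$

*The operator norm of $H$.* Wick's formula is invariant under real orthogonal changes of the Majorana operators. So we may assume that $\|H\|=|H_{12}|$. Take $\Delta=\mathrm i(e_1e_2^\top-e_2e_1^\top)$, and let $\gamma_1\gamma_2A'$ be the part of $A$ whose monomials contain both $\gamma_1$ and $\gamma_2$. By (B.3), $\|H\|=|\ell_\Delta(A)|=|\operatorname{Tr}(\sigma_GA')|$.

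Conjugation by $\gamma_a$ changes the sign of exactly those even monomials that contain $\gamma_a$. Hence
$$\gamma_1\gamma_2A'=\tfrac14\big(A-\gamma_1A\gamma_1-\gamma_2A\gamma_2+\gamma_1\gamma_2A\gamma_2\gamma_1\big),$$
and so $\|H\|\le\|A'\|\le1$.

*The variance of $H$.* Put $O=q(H)-\langle H,G\rangle$ and $\ell'(Y)=\frac12\operatorname{Tr}\sigma_G(OY+YO)$. Expand $\ell'(\gamma_I)$ by Wick's formula. The pairings that match the two Majorana operators of $q(H)$ with each other cancel against $\langle H,G\rangle$. Every other pairing matches them with some $c<d$ in $I$. Grouping by $(c,d)$ shows that $\ell'$ also satisfies (B.3).

Take $\Delta=H-GHG\in\mathcal A$. Polarizing (B.1) gives $\ell'(q(H'))=\langle H',\Delta\rangle=\ell_\Delta(q(H'))$ for all $H'\in\mathcal A$. By (B.3), $\ell'=\ell_\Delta$ on all even operators. Therefore
$$v_G(H)=\langle H,\Delta\rangle=\ell_\Delta(A)=\ell'(A)\le\sqrt{\operatorname{Tr}(\sigma_GA^2)}\sqrt{\operatorname{Tr}(\sigma_GO^2)}\le\sqrt{v_G(H)} ,$$
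which gives $v_G(H)\le1$. ∎

## C Stability of Gaussian States

**Lemma C.1.** *Let $(H_k)$ be bounded with $V_G\le2$, and let $y_k\in\mathbb R$ satisfy $\sum_ky_k^2\le1$. Put $O_k=q(H_k)-\langle H_k,G\rangle+y_k$ and $S=\sum_kO_k^2$. Then $\operatorname{Tr}(\sigma_GS^p)\le(21p)^{2p}$ for every integer $p\ge1$.*

*Proof.* We first reduce to the case $G^2=\mathrm{Id}$. The matrix $J=\sqrt{\mathrm{Id}-G^2}$ is real and commutes with $G$. Hence
$$\tilde G=\begin{pmatrix}G&\mathrm iJ\\-\mathrm iJ&-G\end{pmatrix}$$
is a covariance on $2n$ modes with $\tilde G^2=\mathrm{Id}$. Replace $G$ by $\tilde G$ and each $H_k$ by $H_k\oplus0$. By Wick's formula, this changes neither the hypotheses nor $\operatorname{Tr}(\sigma_GS^p)$.

So let $P_+$ and $P_-=\overline{P_+}$ be complementary projections. Choose an orthonormal basis $(e_j)$ of the range of $P_-$, and put $a_j^*=2^{-1/2}\sum_b(e_j)_b\gamma_b$. These operators satisfy the canonical anticommutation relations, and $\operatorname{Tr}(\sigma_Ga_j^*a_j)=\|P_-\bar e_j\|^2=0$. Thus $\sigma_G$ is the projection onto their vacuum vector $\Omega$.

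Substituting $\gamma_b=\sqrt2\sum_j\big((\bar e_j)_ba_j^*+(e_j)_ba_j\big)$ gives
$$O_k=y_k+2N_k+B_k+B_k^*,\qquad N_k=\sum_{j,l}(h_k)_{jl}\,a_j^*a_l,\qquad B_k=\sum_{j,l}(b_k)_{jl}\,a_j^*a_l^* ,$$
where $(h_k)_{jl}=e_j^*H_ke_l$ and $(b_k)_{jl}=e_j^*H_k\bar e_l$. Since $h_k$ is a compression of $H_k$, we have $\sum_kh_k^2\preceq\mathrm{Id}$. By (B.1), $\sum_k\|b_k\|_F^2=V_G/2\le1$.

View an $r$-particle vector $\phi$ as an antisymmetric tensor. Then $N_k\phi=\sum_{i=1}^rh_k^{(i)}\phi$, where $h_k^{(i)}$ acts on the $i$-th factor. Hence
$$\sum_k\|N_k\phi\|^2\le r\sum_{i=1}^r\sum_k\|h_k^{(i)}\phi\|^2\le r^2\|\phi\|^2 .$$
Also, $B_k\phi$ is $\sqrt{(r+1)(r+2)}$ times the antisymmetrization of $b_k\otimes\phi$. So both $B_k$ and $B_k^*$ have norm at most $(r+2)\|b_k\|_F$ on $r$-particle vectors.

Let $\mathcal F_r$ be the span of the vectors with at most $r$ particles. Each of $N_k$, $B_k$ and $B_k^*$ maps different particle numbers to orthogonal subspaces. The triangle inequality therefore gives
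$$\Big(\sum_k\|O_k\phi\|^2\Big)^{1/2}\le(4r+5)\|\phi\|\qquad\text{for }\phi\in\mathcal F_r .$$
The operator $S$ maps $\mathcal F_r$ into $\mathcal F_{r+4}$. For $\phi\in\mathcal F_r$ and a unit vector $\psi\in\mathcal F_{r+4}$,
$$|\langle\psi,S\phi\rangle|=\Big|\sum_k\langle O_k\psi,O_k\phi\rangle\Big|\le(4r+21)^2\|\phi\| .$$
Applying this with $r=0,4,\dots,4(p-1)$ gives $\|S^p\Omega\|\le(16p+5)^{2p}\le(21p)^{2p}$. ∎

We now match the notation of Definition 2.1. Take the $m=n(2n-1)$ Pauli operators $\mathrm i\gamma_a\gamma_b$ with $a<b$. Identify $H\in\mathcal A$ with the vector $(\operatorname{Im}H_{ab})_{a<b}\in\mathbb R^m$. This is an isometry, under which $q(H)$ is the corresponding linear combination of these operators and $\mu(\rho)$ is the covariance of $\rho$.

Let $Q_G$ be the matrix of the quadratic form $v_G$. For $M=\sum_kH_k\otimes H_k$, both $\sum_kH_k^2$ and $V_G=\operatorname{Tr}(MQ_G)$ are linear in $M$. So $\mathcal P_G$ is given by semidefinite constraints. It has the strictly feasible point $\mathrm{Id}/(4m)$, and $\operatorname{Tr}M\le n$ on it. Thus the assumptions of Appendix A hold. The norm $\|\cdot\|_G$ is also computable by semidefinite programming.

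**Corollary C.2.** *Let $\varepsilon\le1/20$, and let $G,\hat G$ be covariances with $\|\hat G-G\|_G\le D\le1/40$. Then $\sigma_G$ is $(\varepsilon,\lambda,\mathcal P_{\hat G})$-stable with respect to $\hat G$ and $Q_{\hat G}$, where $\lambda=8D+C_1\varepsilon L^2$ and $C_1=84^2e$.*

*Proof.* By Lemma B.2, $\|G-\hat G\|_{\hat G}\le\sqrt2D\le1/20$. Let $M=\sum_kH_k\otimes H_k\in\mathcal P_{\hat G}$ and $y_k=\langle H_k,G-\hat G\rangle$. Then $S_M$ is the operator $S$ of Lemma C.1, and $\operatorname{Tr}(\sigma_GS_M)=V_G+\sum_ky_k^2$.

Lemma B.1 gives $\sum_ky_k^2\le2D^2$. Lemma B.2 gives $|V_G-V_{\hat G}|\le5\sqrt2D$. Together they imply condition 1, and also $V_G\le2$. Condition 2 follows from Lemma C.1, because $p\le4L$. ∎

## D Estimation in Trace Distance

Put $D(\varepsilon)=C_2\varepsilon\log(1/\varepsilon)$, where $C_2$ is a large absolute constant. Fix $\varepsilon_0\le1/20$ with $D(\varepsilon_0)\le1/120$.

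**Lemma D.1 (One Stage).** *Let $\varepsilon\le\varepsilon_0$ and $d_{\rm tr}(\rho,\sigma_G)\le\varepsilon$. Given a covariance $\hat G$ with $\|\hat G-G\|_G\le D(\varepsilon)$, we can find in polynomial time, with probability at least $1-\delta$, a covariance $G^+$ with $\|G^+-G\|_G\le D(\varepsilon)/2$.*

*Proof.* Run Algorithm A.1 with the parameters of Corollary C.2. Since $H\otimes H\in\mathcal P_{\hat G}$ for all $H\in\mathcal V_{\hat G}$, Theorem A.2 gives $\|\hat\mu-G\|_{\hat G}\le13\sqrt{\varepsilon\lambda}$.

Let $G^+$ minimize $\|G^+-\hat\mu\|_{\hat G}$ over all covariances, up to additive error $\varepsilon$. This is a convex program. Then $\|G^+-G\|_{\hat G}\le27\sqrt{\varepsilon\lambda}$. By Lemma B.2,
$$\|G^+-G\|_G\le39\sqrt{\varepsilon\lambda}\le39\sqrt{8C_2+C_1}\;\varepsilon L .$$
This is at most $D(\varepsilon)/2$ when $C_2$ is large enough. ∎

For $s\in[0,1]$, let $\mathcal N_s$ be the channel that conjugates by each $\gamma_a$ independently with probability $(1-\sqrt s)/2$. It multiplies each even monomial $\gamma_I$ by $s^{|I|/2}$. By Wick's formula, $\mathcal N_s(\sigma_G)=\sigma_{sG}$.

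**Proposition D.2.** *Given $\varepsilon\le\varepsilon_0$ and copies of $\rho$, we can compute a covariance $\hat G$ in time $\mathrm{poly}(n,1/\varepsilon,\log(1/\delta))$. If $d_{\rm tr}(\rho,\sigma_G)\le\varepsilon$, then $\|\hat G-G\|_G\le D(\varepsilon)$ with probability at least $1-\delta$.*

*Proof.* Let $J=\lceil n/\varepsilon\rceil$ and $G_j=(j/J)G$. We construct covariances $\hat G_j$ with $\|\hat G_j-G_j\|_{G_j}\le D(\varepsilon)/2$, starting from $\hat G_0=G_0=0$.

By (B.2), $G_{j+1}-G_j$ has norm at most $n/J\le\varepsilon$ with respect to every covariance. So Lemma B.2 gives
$$\|\hat G_j-G_{j+1}\|_{G_{j+1}}\le D(\varepsilon)/\sqrt2+\varepsilon\le D(\varepsilon).$$
Channels contract trace distance, so $\mathcal N_{(j+1)/J}(\rho)$ is $\varepsilon$-close to $\sigma_{G_{j+1}}$. Lemma D.1, applied to this state with failure probability $\delta/J$, produces $\hat G_{j+1}$. We output $\hat G_J$. ∎

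*Proof of Theorem 1.4.* It remains to adapt to the unknown value of $\mathrm{opt}$, which we do by Lepski's method [Lep91]. Let $\varepsilon_j=2^{-j}\varepsilon_0$ and $D_j=D(\varepsilon_j)$. Let $j$ run from $0$ to the first index $J$ with $7D_J\le\eta$.

Run Proposition D.2 with each $\varepsilon_j$ and failure probability $\delta/(J+1)$, and call the results $\hat G^{(j)}$. Output $\hat G^{(j)}$ for the largest $j$ such that
$$\|\hat G^{(j)}-\hat G^{(l)}\|_{\hat G^{(l)}}\le3D_l\qquad\text{for all }l\le j .$$
It is enough to compute these norms up to $D_l/10$.

If $\mathrm{opt}>\varepsilon_0$, the theorem holds trivially for large $C$. Otherwise let $\sigma_G$ be a closest Gaussian state, and let $j^*\le J$ be the largest index with $\varepsilon_{j^*}\ge\mathrm{opt}$. With probability at least $1-\delta$, we have $\|\hat G^{(l)}-G\|_G\le D_l$ for all $l\le j^*$.

By Lemma B.2, the index $j^*$ passes the test, since its left side is at most $2\sqrt2D_l$. So the chosen $j$ is at least $j^*$. The test with $l=j^*$ then gives
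$$\|\hat G^{(j)}-G\|_G\le(3.1\sqrt2+1)D_{j^*}\le6D_{j^*}\le1/20 .$$
By Lemma B.3, the output is within $\mathrm{opt}+6D_{j^*}\le7D_{j^*}$ of $\rho$. Finally, either $j^*=J$ or $\varepsilon_{j^*}<2\,\mathrm{opt}$, and in both cases the claimed bound follows. ∎

## E Applications: High-Temperature Gibbs States

In this section, constants depend on $g$. Join $a,b\in[m]$ by an edge if $X_a$ and $X_b$ share a qubit. This graph has degree at most $g$, so at most $(eg)^s$ connected sets of size $s$ contain a given vertex. Put $\phi_Y=(8eg)^{-|Y|}$. Then, for every $a$,
$$\sum_{Y\ni a,\ Y\text{ connected}}4^{|Y|}\phi_Y\le1 .\tag{E.1}$$

For $r\ge0$, complex variables $z=(z_{j,a})_{0\le j\le r,\,a\in[m]}$ and $Y\subseteq[m]$, define the ordered product
$$Z_Y(z)=2^{-n}\operatorname{Tr}\prod_{j=0}^r\exp\Big(\sum_{a\in Y}z_{j,a}X_a\Big),\qquad Z=Z_{[m]} .$$

**Lemma E.1.** *There is $\beta_1>0$, independent of $r$, with the following property. On the domain where $\sum_j|z_{j,a}|\le\beta_1$ for all $a$, we have $\log Z_Y=\sum_{Y'\subseteq Y}F_{Y'}$, where $Y'$ ranges over nonempty connected sets. Each $F_{Y'}$ is analytic, depends only on the $z_{j,a}$ with $a\in Y'$, and satisfies $|F_{Y'}|\le\phi_{Y'}$.*

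*Proof.* Let $w_Y$ be the sum of those terms of the Taylor series of $Z$ in which exactly the indices $a\in Y$ occur. Then $Z_Y=\sum_{Y'\subseteq Y}w_{Y'}$. Replacing each $X_a$ by $1$ and each variable by its modulus gives $|w_Y|\le(e^{\beta_1}-1)^{|Y|}$. The function $Z_Y$ is multiplicative over the connected components of $Y$, and hence so is $w_Y$.

Thus $Z$ is a polymer partition function. Its polymers are the connected sets, and two of them are incompatible when their union is connected. For small $\beta_1$, every polymer $Y_0$ satisfies
$$\sum_{Y\text{ incompatible with }Y_0}|w_Y|\,e^{|Y|}\phi_Y^{-1}\le(g+1)|Y_0|\sum_{s\ge1}\big(8e^3g^2(e^{\beta_1}-1)\big)^s\le|Y_0| .$$
Apply Fact F.2 with $\alpha(Y)=|Y|$ and $\zeta(Y)=\log(1/\phi_Y)$. Let $F_Y$ be the total contribution of the clusters with union $Y$. Taking $Y_0=\{a\}$ for some $a\in Y$ gives $|F_Y|\le\phi_Y$. ∎

**Lemma E.2.** *Let $\|\theta\|_\infty\le\beta_1/2$ and $\|c-\mu(\sigma_\theta)\|_2\le D$. If $M\succeq0$, $\operatorname{Tr}M\le1$ and $\max_aM_{aa}\le\omega^2$, then for every integer $p\ge1$,*
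$$\operatorname{Tr}(\sigma_\theta S_M^p)\le\big(C(D+\sqrt p+\omega p)\big)^{2p}.$$

*Proof.* For $r\ge2$, let $\kappa(a_1,\dots,a_r)=\partial_{z_{1,a_1}}\cdots\partial_{z_{r,a_r}}\log Z$, evaluated at $z_{0,\cdot}=\theta$ with all other variables zero. Let $\kappa(a)=\mu(\sigma_\theta)_a-c_a$. Differentiating $Z\cdot\exp(-\sum_{j\ge1,a}z_{j,a}c_a)$ gives
$$\operatorname{Tr}\Big(\sigma_\theta\prod_{j=1}^{2p}(X_{a_j}-c_{a_j})\Big)=\sum_\pi\prod_{I\in\pi}\kappa\big((a_j)_{j\in I}\big),$$
where $\pi$ ranges over the partitions of $[2p]$.

Put $x_a=\sqrt{M_{aa}}$, so that $|M_{ab}|\le x_ax_b$. It follows that
$$\operatorname{Tr}(\sigma_\theta S_M^p)\le\sum_\pi\prod_{I\in\pi}u_{|I|},\qquad u_r=\sum_{a_1,\dots,a_r}|\kappa(a_1,\dots,a_r)|\,x_{a_1}\cdots x_{a_r} .$$
By Cauchy–Schwarz, $u_1\le D$.

For $r\ge2$, consider the contribution of one $F_Y$. Let $(a_1,\dots,a_r)\in Y^r$, and let $n_a$ be the number of occurrences of $a$. Cauchy's estimate with radius $\beta_1/(2n_{a_j})$ in the variable $z_{j,a_j}$ bounds the derivative of $F_Y$ by
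$$\phi_Y\prod_a(2n_a/\beta_1)^{n_a}\le\phi_Y(2e/\beta_1)^r\prod_an_a!\,.$$
There are at most $2^{|Y|+r}$ choices of $(n_a)$, and each comes from $r!/\prod_an_a!$ sequences. Also $x_{a_1}\cdots x_{a_r}\le\omega^{r-2}\sum_{a\in Y}x_a^2$. Summing over $Y$ and using (E.1), we get
$$u_r\le r!\,C_0^r\,\omega^{r-2},\qquad C_0=4e/\beta_1 .$$

The sum over partitions is $(2p)!$ times the coefficient of $y^{2p}$ in $\exp(\sum_ru_ry^r/r!)$. At $y=\min\{1/(2C_0\omega),\sqrt p,\,p/D\}$, the exponent is at most $(1+2C_0^2)p$. So the sum is at most $(2p/y)^{2p}e^{(1+2C_0^2)p}$. ∎

Let $\Sigma_\theta$ be the real part of the matrix $(\kappa(a,b))$. It is the symmetrized covariance matrix of the $X_a$ in $\sigma_\theta$. Let $\Lambda_\theta$ be the Jacobian of $\theta\mapsto\mu(\sigma_\theta)$, which is the Hessian of $\log Z$ for $r=0$.

**Lemma E.3.** *On the cube $\|\theta\|_\infty\le\beta_1/2$, the maps $\theta\mapsto\Sigma_\theta$ and $\theta\mapsto\Lambda_\theta$ are $C$-Lipschitz from $\ell_\infty$ to the operator norm. The entries of $\mu(\sigma_\theta)$ and $\Sigma_\theta$ can be computed up to $\xi$ in time $\mathrm{poly}(n,1/\xi)$.*

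*Proof.* By Cauchy's estimate, the derivatives of $F_Y$ of order at most three are $O(\phi_Y)$ on this cube. Therefore every row of $\Sigma_\theta-\Sigma_{\theta'}$ has $\ell_1$ norm at most
$$O(\|\theta-\theta'\|_\infty)\max_a\sum_{Y\ni a}|Y|^2\phi_Y=O(\|\theta-\theta'\|_\infty).$$
The same holds for $\Lambda$. Both matrices are symmetric, so this bounds their operator norms.

For the second claim, dropping the sets with $|Y|>s=O(\log(1/\xi))$ changes each entry by at most $\xi$. There are polynomially many remaining connected sets. By Möbius inversion, $F_Y=\sum_{Y'\subseteq Y}(-1)^{|Y\setminus Y'|}\log Z_{Y'}$. The required derivatives of $\log Z_{Y'}$ are means and covariances in a Gibbs state on at most $gs$ qubits, and we compute them directly. ∎

*Proof of Theorem 1.5.* The $X_a$ are traceless and orthonormal, so $\Lambda_0=\mathrm{Id}$. Using Lemma E.3, choose $\beta\le\min\{1,\beta_1/2\}$ such that $\|\Lambda_\theta-\mathrm{Id}\|\le1/4$ on $[-\beta,\beta]^m$. On this cube, the two relative entropies between $\sigma_\theta$ and $\sigma_{\theta'}$ sum to
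$$\langle\theta-\theta',\mu(\sigma_\theta)-\mu(\sigma_{\theta'})\rangle\le\tfrac54\|\theta-\theta'\|_2^2 .$$
Pinsker's inequality then gives $d_{\rm tr}(\sigma_\theta,\sigma_{\theta'})\le\|\theta-\theta'\|_2$.

First suppose that we know $\varepsilon$, below a small constant, such that $d_{\rm tr}(\rho,\sigma_\theta)\le\varepsilon$. Suppose also that we have $\hat\theta$ in the cube with $\|\hat\theta-\theta\|_2\le D$, where $D\ge C_3\varepsilon\sqrt L$ for a large constant $C_3$. We show how to halve $D$.

By Lemma E.3, we can compute $c\in[-1,1]^m$ and a symmetric $Q$ with $\|c-\mu(\sigma_{\hat\theta})\|_2\le\varepsilon$ and $\|Q-\Sigma_{\hat\theta}\|\le\varepsilon$. Then $\|c-\mu(\sigma_\theta)\|_2\le2D$. Let
$$\mathcal P=\{M\succeq0:\ \operatorname{Tr}M\le1,\ M_{aa}\le1/L\text{ for all }a\},\qquad \lambda=C_4(D+D^2+\varepsilon L),$$
where $C_4$ is a large constant that does not depend on $C_3$. For $M\in\mathcal P$,
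$$\operatorname{Tr}(\sigma_\theta S_M)=\operatorname{Tr}(M\Sigma_\theta)+(\mu(\sigma_\theta)-c)^\top M(\mu(\sigma_\theta)-c).$$
So Lemma E.3 gives condition 1 of stability. Lemma E.2, with $\omega=L^{-1/2}$ and $p\le4L$, gives $\operatorname{Tr}(\sigma_\theta S_M^p)\le(O(D^2+L))^p$. This is condition 2.

Run Algorithm A.1. Any unit vector splits as $h+h'$, where $h'$ consists of its entries of modulus above $L^{-1/2}$. Then $hh^\top\in\mathcal P$ and $\|h'\|_1\le\sqrt L$. The two bounds of Theorem A.2 therefore give
$$\|\hat\mu-\mu(\sigma_\theta)\|_2\le13\sqrt{\varepsilon\lambda}+9\varepsilon\sqrt L .$$

Let $\theta^+$ be the Euclidean projection of $\hat\theta+\hat\mu-c$ onto the cube. Since $\|\Lambda-\mathrm{Id}\|\le1/4$ on the cube,
$$\|\theta^+-\theta\|_2\le D/4+\varepsilon+13\sqrt{\varepsilon\lambda}+9\varepsilon\sqrt L\le D/2 ,$$
provided that $C_3$ is large and $\varepsilon$ is small.

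Start from $\hat\theta=0$ and $D=\sqrt m$. After $O(\log(m/\varepsilon))$ rounds, the error is at most $C_3\varepsilon\sqrt L$. Finally, we remove the knowledge of $\varepsilon$ exactly as in the proof of Theorem 1.4, with $D(\varepsilon)=C_3\varepsilon\sqrt L$ and the Euclidean norm in place of $\|\cdot\|_G$. ∎

## F Standard Facts

The first fact follows from quantum singular value transformation [GSLW19], applied to the standard block encoding of a sum of Pauli operators and to an even polynomial approximation of $f(|x|)$.

**Fact F.1.** *Let $S\succeq0$ be given as a real linear combination of $N$ Pauli operators on $n$ qubits, with coefficients of modulus at most $\alpha$. Let $f:[0,\infty)\to[0,1]$ be $1$-Lipschitz and efficiently computable. In time $\mathrm{poly}(n,N,\alpha,1/\xi)$, one can implement a measurement whose accepting outcome acts as $\rho\mapsto\tilde K\rho\tilde K^*$, where $\|\tilde K-f(S)\|\le\xi$.*

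For the second fact, consider a finite set of polymers with complex weights $w_Y$ and a symmetric, reflexive incompatibility relation. For a set $\Gamma$ of polymers, let $Z(\Gamma)$ be the sum of $\prod w_Y$ over its pairwise compatible subsets. A *cluster* is a set of polymers whose incompatibility graph is connected. A cluster is incompatible with $Y_0$ if one of its members is.

**Fact F.2 ([KP86]).** *Suppose that nonnegative functions $\alpha,\zeta$ satisfy, for every polymer $Y_0$,*
$$\sum_{Y\text{ incompatible with }Y_0}|w_Y|\,e^{\alpha(Y)+\zeta(Y)}\le\alpha(Y_0).$$
*Then $Z(\Gamma)\ne0$ and $\log Z(\Gamma)=\sum_{\mathcal C\subseteq\Gamma}\Phi(\mathcal C)$, where the sum is over clusters. Each $\Phi(\mathcal C)$ is an analytic function of the weights of the polymers in $\mathcal C$. Moreover, for every $Y_0$,*
$$\sum_{\mathcal C\text{ incompatible with }Y_0}|\Phi(\mathcal C)|\,e^{\sum_{Y\in\mathcal C}\zeta(Y)}\le\alpha(Y_0).$$
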